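\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\PP}{\mathsf{PP}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\C}{\mathsf{C}}
\newcommand{\Div}{\mathsf{Div}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cO}{\mathcal{O}}
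\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}

\title{Divisors and the integral Chow ring in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every Chow class on a nonsingular variety over a field of positive characteristic becomes, after a blowup, a polynomial in Cartier divisors with integer coefficients. The statement was known in characteristic $0$ by work of Vishik, and up to a factorial in general. We also determine the relations among divisor classes which hold after blowing up. Neither resolution of singularities nor alterations are used.

The results are deduced from a theorem about arbitrary integral Noetherian schemes. On the Riemann--Zariski space of such a scheme, we resolve the Milnor $K$-sheaves (modulo the symbol $\{-1\}$) by a commutative differential graded algebra of acyclic sheaves built from rational functions and piecewise polynomials. All of their cohomology groups are then calculated by one explicit complex.
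\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $X$ be a nonsingular variety\footnote{A variety is an integral separated scheme of finite type over $k$, and nonsingular means smooth over $k$. Chow groups are taken with $\Z$-coefficients. Tensor, symmetric, and exterior products are over $\Z$.} over a field $k$. The divisor classes typically generate only a small part of the Chow ring $\CH^\star(X)$. New divisors appear on blowups
\[
\pi:X'\to X\,,
\]
and we may ask whether every class $z\in \CH^n(X)$ pulls back to a polynomial in divisors on some $X'$. Two positive answers are known.

\vspace{6pt}
\noindent $\bullet$ With $\Q$-coefficients, Molcho, Pandharipande, and Schmitt \cite[Theorem 20]{MPS} prove that the bChow ring \cite{HPS} of a nonsingular quasi-projective variety is generated by divisors. The argument passes through vector bundles. Since
\[
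c_n(\cO_Z)=(-1)^{n-1}(n-1)!\,[Z]
\]
for a subvariety $Z$ of codimension $n$, the method reaches only the multiple $(n-1)!\,z$.

\vspace{6pt}
\noindent $\bullet$ With $\Z$-coefficients, Vishik \cite[Section 6.1]{Vishik} proves the statement for nonsingular projective varieties in characteristic $0$, where resolution of singularities is available.

\vspace{6pt}
To our knowledge, the integral statement has remained open in positive characteristic. We prove it here over every field.

The blowups which we produce may be singular. The equality is therefore proven in Fulton's operational Chow ring $\A^\star(X')$, see \cite[Chapter 17]{Fulton}. Such an equality is stronger than an equality of cycle classes on $X'$: it remains valid on every variety mapping to $X'$, including the varieties which map into the exceptional locus.

\subsection{The divisor algebra}\label{sec:divalg}

Let $X$ be an integral Noetherian scheme with function field $K$. A \emph{model} of $X$ is the blowup $X'\to X$ of a nonzero coherent ideal. The models form a cofiltered system. Let
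\[
\Div(X)=\varinjlim_{X'}\ \{\text{Cartier divisors on }X'\}\,,
\]
with transition maps given by pullback. Two elements of $\Div(X)$ are \emph{disjoint} if, on some model, they are effective divisors with disjoint supports. We define two graded rings,
\[
\PP^\star(X)=\frac{\Sym^\star\Div(X)}{(\,D\cdot D'\ :\ D,D'\text{ disjoint}\,)}\,,
\qquad
\R^\star(X)=\frac{\PP^\star(X)}{(\,\dv f\ :\ f\in K^\times\,)}\,.
\]
We will see in Section \ref{sec:pp} that $\PP^\star(X)$ is the ring of \emph{piecewise polynomials} on the space of valuations of $K$ centered on $X$. We call $\R^\star(X)$ the \emph{divisor algebra}. The definition is parallel to the description of the Chow rings of toric varieties and their blowups in \cite{Brion,FS}.

If $X$ is a variety, first Chern classes satisfy both sets of relations and define a ring homomorphism
\[
\Phi:\R^\star(X)\to\varinjlim_{X'}\A^\star(X')\,.
\]

\subsection{Results for nonsingular varieties}

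\begin{theorem}\label{thm:main}
Let $X$ be a nonsingular variety over an arbitrary field. There is an injective homomorphism of graded rings
\[
\Psi:\CH^\star(X)\to\R^\star(X)
\]
with the following properties.
\begin{enumerate}[(i)]
\item The composition $\Phi\circ\Psi$ is the pullback map. Hence, for every $z\in\CH^n(X)$, there exist a blowup $\pi:X'\to X$, Cartier divisors $D_1,\ldots,D_m$ on $X'$, and a polynomial $P\in\Z[x_1,\ldots,x_m]$, homogeneous of degree $n$, such that
\[
\pi^\star z=P(D_1,\ldots,D_m)\ \in\A^n(X')\,.
\]
\item For every divisor $D$ on $X$, we have $\Psi(D)=D$.
\item If $z$ is supported on a closed subset $Z\subsetneq X$, then $P$ can be chosen so that every monomial contains an effective divisor lying over $Z$.
\end{enumerate}
\end{theorem}

Property (ii) controls the relations. If an integer polynomial in divisor classes vanishes in $\CH^\star(X)$, then it vanishes in $\R^\star(X)$. In other words, \emph{after a blowup, every relation among divisor classes is a formal consequence of linear equivalence and disjointness.}

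A version of Theorem \ref{thm:main} for Chow groups with coefficients in Milnor $K$-theory is given in Section \ref{sec:higher}.

\subsection{Milnor $K$-sheaves of arbitrary Noetherian schemes}\label{sec:intromilnor}

By Bloch's formula, the Chow groups of a nonsingular variety are cohomology groups of Milnor $K$-sheaves. The latter make sense on singular models, and we calculate their limit without any hypothesis on the singularities or the base.

For a field $F$, let
\[
\M(F)=K^M_\star(F)/(\{-1\})=\Lambda^\star\big(F^\times/\{\pm1\}\big)\big/\big(a\wedge(1-a)\ :\ a\neq0,1\big)\,.
\]
The two descriptions agree since $\{a,a\}=\{a,-1\}$ in Milnor $K$-theory. The class of $a\in F^\times$ is denoted by $\{a\}\in\M_1(F)$. For a locally ringed space $Y$, let $\cK_n$ be the subsheaf of
\[
U\ \mapsto\ \prod_{y\in U}\M_n(\kappa(y))
\]
consisting of the sections which are locally sums of symbols $\{u_1,\ldots,u_n\}$ with $u_i\in\cO_Y^\times$. The sheaf of graded rings $\cK=\bigoplus_n\cK_n$ admits pullbacks along all morphisms.

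For $X$ and $K$ as in Section \ref{sec:divalg}, define
\begin{equation}\label{eq:C}
\C(X)=\frac{\M(K)\otimes\PP^\star(X)}{\big(\,\{1-f\}\otimes D\,\big)}\,.
\end{equation}
Here, $f$ runs through $K\setminus\{0,1\}$, and $D$ runs through the effective divisors supported in the zero locus of $f$ on a model where $f$ defines a morphism to $\mathbb{P}^1$. Let $\C^q_n(X)$ be the image of $\M_{n-q}(K)\otimes\PP^q(X)$. We give $\{f\}$ total degree $1$ and $D$ total degree $2$.

\begin{theorem}\label{thm:general}
Let $X$ be an integral Noetherian scheme. The rules
\[
d\{f\}=\dv f\,,\qquad dD=0
\]
make $\C(X)$ a commutative differential graded algebra. There are isomorphisms, compatible with products,
\[
\varinjlim_{X'}H^q(X',\cK_n)\ \cong\ H^q\big(\C_n^\bullet(X)\big)\qquad\text{for all }n,q\geq 0\,.
\]
In particular, the limit vanishes for $q>n$, and
\[
\bigoplus_n\ \varinjlim_{X'}H^n(X',\cK_n)\ \cong\ \R^\star(X)\,.
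\]
\end{theorem}

The proof takes place on the Riemann--Zariski space $\fX$ of $X$ and has three steps:
\begin{itemize}
\item Piecewise polynomials extend from every quasi-compact open subset of $\fX$ (Proposition \ref{prop:pp}). The only desingularization required is the unimodular subdivision of fans.
\item The algebra \eqref{eq:C} is the algebra of global sections of an acyclic sheaf $\cC$ (Proposition \ref{prop:acyclic}).
\item The complex $\cC$ resolves $\cK$ (Proposition \ref{prop:exact}). The argument is an induction on the rank of a valuation.
\end{itemize}

The closest earlier calculation of which we are aware is by Mikami \cite{Mikami}. He identifies the tropical cohomology of a nonsingular variety over a trivially valued field with the cohomology of tropical Milnor $K$-sheaves and recovers $\CH^\star(X)\otimes\Q$. His results have $\Q$-coefficients and rest on $\mathbb{A}^1$-invariance. The vanishing for $q>n$ is analogous to the theorem of Kerz and Strunk \cite{KS} that classes in negative $K$-theory are killed by blowups.

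\section{Chow rings of nonsingular varieties}

We derive here Theorem \ref{thm:main} from the results of Section \ref{sec:resolution}. Sections \ref{sec:pp} and \ref{sec:resolution} do not depend upon the present section.

\subsection{Definitions and comparisons}

\subsubsection{Cycle complexes}

Let $Y$ be a scheme of finite type over $k$. Let $\cG_Y$ be the quotient of Rost's cycle complex for Milnor $K$-theory \cite[Section 3]{Rost} by the multiples of $\{-1\}$. It is a complex of flasque sheaves,
\[
\cG_Y(U)=\bigoplus_{y\in U}\M(\kappa(y))\,,
\]
with differential given by residues. If the closure of $y$ has dimension $m$, we place $\M_j(\kappa(y))$ in degree $j-2m$ and weight $j-m$. The complex of global sections in weight $-m$ ends with
\[
\bigoplus_{\dim y=m+1}\kappa(y)^\times/\{\pm1\}\ \longrightarrow\ \bigoplus_{\dim y=m}\Z\,.
\]
The cohomology in degree $-2m$ and weight $-m$ is therefore $\CH_m(Y)$, exactly as before taking the quotient.

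We place $\cK_n$ in degree $n$ and weight $n$, with zero differential. Then $H^n(Y,\cK_n)$ has even total degree $2n$, and $\bigoplus_nH^n(Y,\cK_n)$ is a commutative ring.

A line bundle $L$ has a class $\cl(L)\in H^1(Y,\cK_1)$ obtained from $H^1(Y,\cO_Y^\times)$. We fix the sign as follows: if $Y$ is integral, $\cl(\cO(D))$ is represented by the cocycle $D$ in the resolution
\begin{equation}\label{eq:cartier}
k(Y)^\times\longrightarrow k(Y)^\times/\cO_Y^\times
\end{equation}
of $\cO_Y^\times$.

\subsubsection{Operational classes}

The following construction is the analogue for $\cK$ of Gillet's cap product \cite{Gillet}.

\begin{proposition}\label{prop:operational}
There is a homomorphism of graded rings
\[
\bigoplus_nH^n(Y,\cK_n)\to\A^\star(Y)
\]
which commutes with pullbacks and sends $\cl(L)$ to $c_1(L)$.
\end{proposition}

\begin{proof}
Sections of $\cK$ act on $\cG_Y$ by pointwise multiplication. Multiplication by a unit anticommutes with the differential \cite[Section 4]{Rost}, so $\cG_Y$ is a differential graded $\cK$-module. Taking hypercohomology gives a module structure
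\[
\cap:\ H^n(Y,\cK_n)\otimes\CH_m(Y)\to\CH_{m-n}(Y)\,.
\]
By pullback, $H^n(Y,\cK_n)$ acts on the Chow groups of every $T\to Y$.

By \cite[Theorem 17.1]{Fulton}, the action defines an operational class once it commutes with proper pushforward, flat pullback, and the Gysin maps obtained from $\{0\}\subset\mathbb{A}^1$. The three operations are induced by maps of complexes of flasque sheaves on $T$,
\[
f_\star\cG_{T'}\to\cG_T\,,\qquad \cG_T\to g_\star\cG_{T'}\,,\qquad \partial\circ\{t\}\circ j^\star:\ \cG_T\to i_\star\cG_{T_0}\,.
\]
Here, $f$ is proper, $g$ is flat, $i:T_0\to T$ is the zero locus of a function $t$, $j$ is the inclusion of the complement, and $\partial$ is the boundary map. All three have even degree and commute with multiplication by units \cite[Section 4]{Rost}. They are therefore $\cK$-linear and commute with the action.

To prove the last claim, it suffices to evaluate on the fundamental class of an integral $T$. Write $L|_T=\cO(D)$. The map $u\mapsto\{u\}\cdot[T]$ extends to a map from the complex \eqref{eq:cartier} for $T$ to $\cG_T$, which sends a Cartier divisor to the associated cycle. Hence, $\cl(L)\cap[T]=[D]$.
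\end{proof}

\subsubsection{Bloch's formula}

Let $\widehat{\cK}$ be the sheaf of improved Milnor $K$-rings of Kerz. Over an infinite field, $\widehat{\cK}$ is the usual Milnor $K$-sheaf. We require the following results of \cite{Kerz1} and \cite[Proposition 10 and Theorem 13]{Kerz2}:
\begin{enumerate}[(a)]
\item The improved Milnor $K$-ring of a local ring is generated by symbols of units, and agrees with the Milnor $K$-ring for a field.
\item On a regular scheme over a field, the Gersten complex for Milnor $K$-theory is a resolution of $\widehat{\cK}_n$.
\end{enumerate}
By (a), evaluation in the residue fields defines a ring homomorphism $\widehat{\cK}\to\cK$. For a nonsingular variety $X$, consider the composition of ring homomorphisms
\[
\theta:\ \bigoplus_nH^n(X,\widehat{\cK}_n)\to\bigoplus_nH^n(X,\cK_n)\to\A^\star(X)\cong\CH^\star(X)\,,
\]
where the last map is evaluation on $[X]$, see \cite[Corollary 17.4]{Fulton}. The map $\theta$ is induced by the resolution (b) followed by the quotient map to $\cG_X$. The quotient does not change the Chow groups, so $\theta$ is an isomorphism.

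\subsection{Proof of Theorem \ref{thm:main}}

We define $\Psi$ to be the composition
\[
\CH^\star(X)\xrightarrow{\ \theta^{-1}\ }\bigoplus_nH^n(X,\widehat{\cK}_n)\longrightarrow\bigoplus_n\varinjlim_{X'}H^n(X',\cK_n)\ \cong\ \R^\star(X)\,.
\]
The last isomorphism is given by Theorem \ref{thm:general}. It matches $\cl(\cO(D))$ with $D$, as explained in Section \ref{sec:proofgeneral}. Property (ii) now follows from Proposition \ref{prop:operational}.

Let $z\in\CH^n(X)$, and write $\Psi(z)=P(D_1,\ldots,D_m)$. The image of $\theta^{-1}(z)$ and the class
\[
P\big(\cl(\cO(D_1)),\ldots,\cl(\cO(D_m))\big)
\]
agree in the direct limit, so they agree in $H^n(X',\cK_n)$ for some model $\pi:X'\to X$. Applying Proposition \ref{prop:operational} yields (i). Since
\[
z=\pi_\star\big(\pi^\star z\cap[X']\big)\,,
\]
the map $\Psi$ is injective.

Finally, suppose that $z$ is supported on $Z$, and let $U\subset\fX$ be the preimage of $X\setminus Z$. The isomorphism $\theta$ commutes with restriction to open sets. Hence, $\Psi(z)$ maps to zero in $H^n(U,\cK_n)$. By formula \eqref{eq:open} of Section \ref{sec:proofgeneral}, $\Psi(z)$ lies in the ideal generated by the effective divisors whose support does not meet $U$. We obtain (iii). \qed

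\subsection{Chow groups with coefficients}\label{sec:higher}

The groups $H^q(X,\widehat{\cK}_n)$ are Rost's Chow groups with coefficients in Milnor $K$-theory. For $q<n$, the symbol $\{-1\}$ may contribute, so we invert $2$.

\begin{proposition}\label{prop:higher}
Let $X$ be a nonsingular variety over an arbitrary field. For all $q$ and $n$, the map
\[
H^q(X,\widehat{\cK}_n)\otimes\Z[\tfrac12]\to H^q\big(\C^\bullet_n(X)\big)\otimes\Z[\tfrac12]
\]
obtained from Theorem \ref{thm:general} is split injective.
\end{proposition}

\begin{proof}
For a class $\xi\in H^q(X',\cK_n)$, consider $\pi_\star(\xi\cap[X'])$ in the cohomology of $\cG_X(X)$. Proper pushforward is $\cK$-linear, so the result is unchanged when $\xi$ is pulled back to a higher model. We obtain a map from the direct limit.

The composition with the map from $H^q(X,\widehat{\cK}_n)$ is induced by the quotient map from the Gersten complex to $\cG_X$. The kernel of the quotient map is killed by $2$. The composition is therefore an isomorphism after inverting $2$.
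\end{proof}

After inverting $2$, every class is thus represented by a sum of expressions $\{f_1,\ldots,f_{n-q}\}\cdot D_1\cdots D_q$.

\vspace{8pt}
Our methods leave two questions open in positive characteristic.

\vspace{8pt}
\noindent{\bf Question A.} {\em Can the blowup $X'$ in Theorem \ref{thm:main} be chosen to be nonsingular?}

\vspace{8pt}
\noindent{\bf Question B.} {\em Is $\Phi$ surjective for every variety?}

\vspace{8pt}
A positive answer to Question B would imply that the integral operational Chow ring is commutative. The proof of commutativity in \cite[Example 17.4.4]{Fulton} assumes resolution of singularities.

\section{Piecewise polynomials on the Riemann--Zariski space}\label{sec:pp}

\subsection{Conventions}\label{sec:conventions}

From now on, $X$ is an integral Noetherian scheme with function field $K$. The \emph{Riemann--Zariski space} is the limit of locally ringed spaces
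\[
\fX=\varprojlim_{X'}X'\,.
\]
We use the following standard facts, see \cite[Chapter 0 and Chapter II, Appendix E]{FK}.
\begin{enumerate}[(a)]
\item The space $\fX$ is spectral and irreducible. The projections to the models are surjective. The quasi-compact open sets are exactly the preimages of open sets of models.
\item The local ring $\cO_v$ at $v\in\fX$ is the direct limit of the local rings of the images of $v$, and is a valuation ring of $K$. We denote the value group by $\Gamma_v$ and the residue field by $\kappa(v)$. The generizations of $v$ correspond to the prime ideals of $\cO_v$.
\item For a compatible system of abelian sheaves $\cF_{X'}$ on the models, $\varinjlim H^q(X',\cF_{X'})$ is the cohomology of the direct limit of their inverse images on $\fX$.
\end{enumerate}
Since $\cO_v$ birationally dominates a Noetherian local ring, $v$ has finite rank by Abhyankar's inequality \cite{Abhyankar}.

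A sheaf $\cF$ on $\fX$ is \emph{quasi-flasque} if $\cF(\fX)\to\cF(U)$ is surjective for every quasi-compact open $U$. The following properties are proven as for flasque sheaves, using finite covers, see \cite{Kempf}:
\begin{itemize}
\item A short exact sequence with quasi-flasque first term is exact on sections over quasi-compact open sets.
\item Quasi-flasque sheaves are closed under extensions, cokernels of injections, and filtered direct limits.
\item Quasi-flasque sheaves have no higher cohomology on quasi-compact open sets.
\end{itemize}
Suppose that $\cF$ is quasi-flasque with torsion-free stalks, and let $B$ be an abelian group. By applying the above to a two-term free resolution of $B$, we see that $B\otimes\cF$ is quasi-flasque and that
\begin{equation}\label{eq:tensor}
(B\otimes\cF)(U)=B\otimes\cF(U)
\end{equation}
for quasi-compact $U$.

\subsection{Divisors}

Let $\cD=K^\times/\cO_\fX^\times$. The stalk of $\cD$ at $v$ is $\Gamma_v$, and $\cD(\fX)=\Div(X)$ by (c). We write $v(D)\in\Gamma_v$ for the germ of $D$. The set $\{v: v(D)\geq0\}$ is open, and is all of $\fX$ exactly when $D$ is effective on some model.

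Since $\Gamma_v$ is totally ordered, any two divisors are locally comparable. The pointwise minimum and maximum of two divisors are therefore again divisors. In particular, $D=D^+-D^-$ with $D^{\pm}=\max(\pm D,0)$. Two divisors are disjoint exactly when their minimum is $0$.

The support $\supp D=\{v:v(D)\neq0\}$ is closed with quasi-compact complement. For a quasi-compact open $U\subset \fX$, let
\[
I(U)\subset\PP^\star(X)
\]
be the ideal generated by the divisors which vanish on $U$. It is generated by effective divisors.

\begin{lemma}\label{lem:supports}
Let $U$, $U_1$, $U_2$ be nonempty quasi-compact open subsets of $\fX$.
\begin{enumerate}[(i)]
\item The complement of $U$ is the support of an effective divisor.
\item If $D$ and $B$ are effective and $\supp D\subset\supp B$, then $D\leq NB$ for some integer $N$.
\item We have $I(U_1\cap U_2)=I(U_1)+I(U_2)$.
\end{enumerate}
\end{lemma}

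\begin{proof}
For (i), write $U$ as the preimage of an open set of a model, and blow up the complement.

For (ii), choose a model $X'$ on which both divisors are effective. Since $\fX\to X'$ is surjective, the supports on $X'$ are also nested. The claim follows since $X'$ is Noetherian.

For (iii), let $B_i$ be effective with support $\fX\setminus U_i$. An effective $D$ which vanishes on $U_1\cap U_2$ satisfies $D\leq N(B_1+B_2)$ by (ii). Then $D_1=\min(D,NB_1)$ vanishes on $U_1$. Moreover, $0\leq D-D_1\leq NB_2$, so $D-D_1$ vanishes on $U_2$. The other inclusion is clear.
\end{proof}

\subsection{The sheaf of piecewise polynomials}

\begin{definition}
The \emph{sheaf of piecewise polynomials} on $\fX$ is the symmetric algebra $\cP=\Sym^\star\cD$. The stalk at $v$ is $\Sym^\star\Gamma_v$.
\end{definition}

At every point, one of two disjoint divisors vanishes. Hence, there is a natural map $\PP^\star(X)\to\cP(\fX)$. We will reduce its study to the Stanley--Reisner description \cite{Billera} of the piecewise polynomials on a unimodular fan.

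\begin{proposition}\label{prop:pp}
For every nonempty quasi-compact open $U\subset\fX$, the map
\[
\PP^\star(X)/I(U)\to\cP(U)
\]
is an isomorphism. In particular, $\cP(\fX)=\PP^\star(X)$, and $\cP$ is quasi-flasque.
\end{proposition}

\begin{proof}
In degree $0$, both sides are $\Z$ since $\fX$ is irreducible. We consider positive degrees.

\vspace{4pt}
\noindent\emph{Injectivity.} Let $F\in\Z[t_1,\ldots,t_N]$ be homogeneous of positive degree, and let $E_1,\ldots,E_N\in\Div(X)$ be such that $F(E_1,\ldots,E_N)$ vanishes in $\cP(U)$. Write
\[
E(v)=\big(v(E_1),\ldots,v(E_N)\big)\in\Gamma_v^N\,.
\]
For $v\in U$, let $L_v$ be the lattice of integral linear forms which vanish at $E(v)$. The group $\Z^N/L_v$ injects into $\Gamma_v$. An injection of torsion-free groups induces an injection of symmetric algebras. Therefore, $F$ vanishes on the subspace of $\RR^N$ cut out by $L_v$.

The forms in $L_v$ vanish at $E(v')$ for all $v'$ near $v$. By quasi-compactness, there are rational subspaces $H_1,\ldots,H_s\subset\RR^N$ such that $F$ vanishes on each $H_j$ and, for every $v\in U$, the point $E(v)$ satisfies the equations of some $H_j$.

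Choose a complete unimodular fan in $\RR^N$ in which each $H_j$ is a union of cones, and let $\Sigma$ be the barycentric subdivision. Then $\Sigma$ is unimodular and has two further properties:
\begin{enumerate}[(1)]
\item a set of rays spans a cone of $\Sigma$ if every pair among them does,
\item a cone of $\Sigma$ lies in some $H_j$ if each of its rays lies in $H_1\cup\cdots\cup H_s$.
\end{enumerate}

By Farkas' lemma, a finite system of strict or weak homogeneous linear inequalities with integer coefficients which has a solution in a totally ordered abelian group also has a solution in $\Q$. The covering and incidence relations among the cones of $\Sigma$ and the subspaces $H_j$ therefore hold for $\Gamma_v$-valued points. Let $e_\rho$ be the primitive generator of the ray $\rho$. For every $v\in\fX$, we obtain a unique expression
\[
E(v)=\sum_\rho e_\rho\otimes\gamma_\rho(v)\,,\qquad 0\leq \gamma_\rho(v)\in\Gamma_v\,,
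\]
in which the rays with $\gamma_\rho(v)>0$ span a cone. On the open set where $E(v)$ lies in a given maximal cone, $\gamma_\rho(v)$ is a fixed integral linear combination of the $v(E_i)$. Hence, there are effective divisors $D_\rho\in\Div(X)$ with $v(D_\rho)=\gamma_\rho(v)$.

Let $G$ be the polynomial in variables $x_\rho$ obtained from $F$ by substituting $t=\sum_\rho x_\rho e_\rho$. Then
\[
F(E_1,\ldots,E_N)=G\big((D_\rho)_\rho\big)\,.
\]
Consider a monomial of $G$ with nonzero coefficient.

If the rays of the monomial do not span a cone, then two of them do not span a cone by (1). The corresponding divisors are disjoint, so the monomial is zero in $\PP^\star(X)$.

If the rays span a cone $\sigma$, then $F|_\sigma\neq0$, so $\sigma$ lies in no $H_j$. By (2), some ray $\rho$ of $\sigma$ lies in no $H_j$. For $v\in U$, the point $E(v)$ lies in a cone contained in some $H_j$, so $\gamma_\rho(v)=0$. The monomial therefore lies in $I(U)$.

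\vspace{4pt}
\noindent\emph{Surjectivity.} A section of $\cP$ is locally a polynomial in principal divisors, and hence is locally the restriction of an element of $\PP^\star(X)$. By induction on the size of a finite cover, it suffices to treat a section on $U_1\cup U_2$ which is given by $P_i\in\PP^\star(X)$ on the nonempty quasi-compact open set $U_i$.

By injectivity and Lemma \ref{lem:supports}(iii), we have $P_1-P_2=Q_1+Q_2$ with $Q_i\in I(U_i)$. The element $P_1-Q_1=P_2+Q_2$ restricts to the given section.
\end{proof}

\subsection{Piecewise polynomials with support}\label{sec:support}

Let $Z\subset\fX$ be closed with quasi-compact complement $V$. Let $\cP_Z\subset\cP$ be the ideal of sections which vanish on $V$. On a cone stack, piecewise polynomials subject to such a vanishing condition are the \emph{homological piecewise polynomials} of \cite{PRSS}, where they calculate the Chow groups of closed substacks of Artin fans.

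The sheaf $\cP_Z$ is quasi-flasque. Indeed, a section over $U$ can be glued to $0$ over $V$ and then extended by Proposition \ref{prop:pp}. If $Z\neq\fX$, we have $\cP_Z(\fX)=I(V)$.

To describe the stalks, fix $v\in\fX$ with value group $\Gamma$. Let
\[
0=\fp_0\subset\fp_1\subset\cdots\subset\fp_r=\fm
\]
be the prime ideals of $\cO_v$, and let $w_0,\ldots,w_r=v$ be the corresponding generizations. The value group of $w_i$ is $\Gamma/\Delta_i$, where
\[
\Gamma=\Delta_0\supset\Delta_1\supset\cdots\supset\Delta_r=0
\]
are the convex subgroups. Let $S=\Sym^\star\Gamma$, let $J_i\subset S$ be the ideal generated by $\Delta_i$, and set $J_{-1}=S$. For $i\geq0$, the quotient $S/J_i=\Sym^\star(\Gamma/\Delta_i)$ is torsion-free.

\begin{lemma}\label{lem:stalk}
If $v\notin Z$, the stalk of $\cP_Z$ at $v$ is $J_r=0$. Otherwise, the stalk is $J_{i-1}$, where $i$ is minimal with $w_i\in Z$.
\end{lemma}

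\begin{proof}
The first claim is clear. If $i=0$, then $Z=\fX$. Suppose that $i\geq1$. A germ supported in $Z$ vanishes at $w_{i-1}$ and so lies in $J_{i-1}$.

Conversely, write $Z=\supp B$ with $B$ effective. Then $v(B)\in\Delta_{i-1}\setminus\Delta_i$, so $v(B)$ generates $\Delta_{i-1}$ as a convex subgroup. Let $\gamma=v(g)$ be a positive element of $\Delta_{i-1}$, and choose $N$ with $\gamma\leq Nv(B)$. The divisor $\min\big((\dv g)^+,NB\big)$ is supported in $Z$ and has germ $\gamma$.
\end{proof}

\section{A resolution of the Milnor $K$-sheaves}\label{sec:resolution}

\subsection{Definitions}

For $f\in K\setminus\{0,1\}$, let
\[
Z_f=\{v\in\fX: v(f)>0\}=\supp\,(\dv f)^+\,.
\]

\begin{definition}
Let $\cR\subset\M(K)\otimes\cP$ be the sheaf of ideals
\[
\cR=\sum_{f\in K\setminus\{0,1\}}\big(\{1-f\}\cdot\M(K)\big)\otimes\cP_{Z_f}\,,
\]
and let $\cC=(\M(K)\otimes\cP)/\cR$. We write $\cC^q_n$ for the image of $\M_{n-q}(K)\otimes\cP^q$ and $\cC^q=\bigoplus_n\cC^q_n$.
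\end{definition}

No $Z_f$ contains the generic point, so $\cC^0$ is the constant sheaf $\M(K)$. At the other end, $\cC^n_n=\cP^n$.

In the notation of Section \ref{sec:support}, let $I_i\subset\M(K)$ be the ideal generated by the symbols $\{u\}$ with $u\in1+\fp_i$. By Lemma \ref{lem:stalk},
\begin{equation}\label{eq:stalk}
\cC_v=\big(\M(K)\otimes S\big)\Big/\sum_{i=1}^rI_i\otimes J_{i-1}\,.
\end{equation}

\begin{lemma}\label{lem:differential}
The rules $d\{f\}=\dv f$ and $d(\cP)=0$ define a differential $d:\cC^q_n\to\cC^{q+1}_n$ which satisfies the graded Leibniz rule.
\end{lemma}

\begin{proof}
The rules define the Koszul differential on $\Lambda^\star(K^\times/\{\pm1\})\otimes\cP$. We check at each point $v$ that the kernel of the map to $\cC$ is preserved.

The generators $\{u\}\otimes\gamma$ with $u\in1+\fp_i$ and $\gamma\in\Delta_{i-1}$ are cycles, since $v(u)=0$. For the Steinberg relations, we have
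\[
d\big(\{f\}\{1-f\}\big)=\{1-f\}\otimes v(f)-\{f\}\otimes v(1-f)\,.
\]
If $v(f)>0$, then $f\in\fp_i\setminus\fp_{i-1}$ for some $i\geq 1$. Hence, $v(f)\in\Delta_{i-1}$, and the right side equals $\{1-f\}\otimes v(f)\in I_i\otimes J_{i-1}$. The case $v(1-f)>0$ is symmetric.

If $v(f)<0$, then $v(1-f)=v(f)$. The right side equals $-\{1-g\}\otimes v(g)$ for $g=1/f$, and we are in the first case. In the remaining case, both valuations are zero.
\end{proof}

\begin{example}
Let $X$ be a nonsingular curve, so $\fX=X$. For $q\geq1$, the group $\PP^q(X)$ has basis $\{x^q\}$ indexed by the closed points $x$. With a uniformizer $t_x$ at each point,
\[
\cC^q(X)=\bigoplus_x\Big(\M(\kappa(x))\oplus\{t_x\}\,\M(\kappa(x))\Big)\,x^q\,,\qquad d\big(\{t_x\}\,x^q\big)=x^{q+1}\,.
\]
The complex is exact for $q\geq2$, and the cycles for $q=1$ are $\bigoplus_x\M(\kappa(x))\,x$. Truncation recovers the Gersten complex of $X$.
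\end{example}

\begin{example}
The support condition matters in higher rank. Let $s,t$ be local coordinates at a point of a nonsingular surface, and let $v$ be the rank $2$ valuation of the flag $\{s=t=0\}\subset\{t=0\}$. Then $\{1-s\}\otimes v(s)$ vanishes in $\cC_v$. However, $\{1-s\}\otimes v(t)$ does not: it records the residue of $\{t,1-s\}$ along the curve $t=0$.
\end{example}

\subsection{Acyclicity}

\begin{proposition}\label{prop:acyclic}
The sheaves $\cR$ and $\cC$ are quasi-flasque, and $\cC(\fX)=\C(X)$.
\end{proposition}

\begin{proof}
Write $\M=\M(K)$. The sheaf $\cR$ is the filtered union of the finite sums
\[
\cR'=\sum_{j=1}^mA_j\otimes\cP_{Z_j}\,,\qquad A_j=\{1-f_j\}\cdot\M\,,\quad Z_j=Z_{f_j}\,.
\]
Fix such a sum. List the subsets of $\{1,\ldots,m\}$ as $T_1,\ldots,T_{2^m}$ in order of nonincreasing size. Set
\[
Y_l=\bigcap_{j\in T_l}Z_j\,,\qquad W_l=Y_1\cup\cdots\cup Y_l\,,\qquad B_l=\sum_{j\in T_l}A_j\,.
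\]
Then $W_0=\emptyset$ and $W_{2^m}=\fX$. A point $w$ lies in $W_l\setminus W_{l-1}$ exactly when $\{j:w\in Z_j\}=T_l$.

The quotient $\mathcal{Q}_l=\cP_{W_l}/\cP_{W_{l-1}}$ is quasi-flasque, and has torsion-free stalks by Lemma \ref{lem:stalk}. We filter $\cR'$ by the subsheaves
\[
\cR'_l=\cR'\cap\big(\M\otimes\cP_{W_l}\big)
\]
and claim that
\begin{equation}\label{eq:graded}
\cR'_l/\cR'_{l-1}=B_l\otimes\mathcal{Q}_l\ \subset\ \M\otimes\mathcal{Q}_l\,.
\end{equation}

We check \eqref{eq:graded} at a point $v$. The generizations of $v$ in $W_l\setminus W_{l-1}$ form an interval $w_a,\ldots,w_b$. If the interval is empty, the stalk of $\mathcal{Q}_l$ vanishes. Otherwise, the stalks of $\cP_{W_l}$ and $\cP_{W_{l-1}}$ are $J_{a-1}$ and $J_b$.

For $j\in T_l$, we have $w_a\in Z_j$, so the stalk of $\cP_{Z_j}$ contains $J_{a-1}$. For $j\notin T_l$, we have $w_b\notin Z_j$, so the stalk of $\cP_{Z_j}$ is contained in $J_b$. Therefore,
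\[
B_l\otimes J_{a-1}\ \subset\ \cR'_v\ \subset\ B_l\otimes S+\M\otimes J_b\,.
\]
The first inclusion gives $\supset$ in \eqref{eq:graded}. Since $S/J_{a-1}$ is torsion-free, the map
\[
(\M/B_l)\otimes(J_{a-1}/J_b)\to(\M/B_l)\otimes(S/J_b)
\]
is injective. The second inclusion then gives $\subset$ in \eqref{eq:graded}.

By \eqref{eq:graded}, $\cR'$ is an iterated extension of quasi-flasque sheaves. Hence, $\cR'$, $\cR$, and $\cC$ are quasi-flasque. By \eqref{eq:tensor},
\[
\cC(\fX)=\big(\M\otimes\PP^\star(X)\big)/\cR(\fX)\,.
\]

It remains to identify $\cR(\fX)$. If $T_l=\emptyset$, then $B_l=0$. Otherwise, $W_l\neq\fX$, and Lemma \ref{lem:supports}(iii) gives
\[
\cP_{W_l}(\fX)=\cP_{Y_l}(\fX)+\cP_{W_{l-1}}(\fX)\,.
\]
So $B_l\otimes\cP_{Y_l}(\fX)\subset\cR'_l(\fX)$ surjects onto the global sections of \eqref{eq:graded}. By induction on $l$,
\[
\cR'(\fX)=\sum_{j=1}^mA_j\otimes\cP_{Z_j}(\fX)\,.
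\]
The ideal $\cP_{Z_f}(\fX)$ is generated by the effective divisors supported in $Z_f$. Thus, $\cR(\fX)$ is the ideal of relations in \eqref{eq:C}.
\end{proof}

\subsection{Exactness}

Fix $v\in\fX$ with valuation ring $\cO$, maximal ideal $\fm$, residue field $\kappa$, and value group $\Gamma$. For a convex subgroup $\Delta\subset\Gamma$, set
\[
V_\Delta=\{f\in K^\times:v(f)\in\Delta\}\big/\pm(1+\fm)\,.
\]
The group $V_\Delta$ is an extension of $\Delta$ by $\kappa^\times/\{\pm1\}$. Define
\[
\N_\Delta=\Lambda^\star V_\Delta\big/\big(a\wedge(1-a)\ :\ a\in\kappa\setminus\{0,1\}\big)\,,\qquad \N=\N_\Gamma\,.
\]
For $\Delta=0$, we obtain $\M(\kappa)$. The first part of the following result is a variant of a calculation of Bass and Tate \cite{BT}.

\begin{lemma}\label{lem:koszul}
\begin{enumerate}[(i)]
\item The ring $\N$ is the quotient of $\M(K)$ by the ideal generated by the symbols $\{u\}$ with $u\in1+\fm$.
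\item The Koszul complex $\N\otimes\Sym^\star(\Gamma/\Delta)$, with $d\{f\}=v(f)$, has cohomology only in symmetric degree $0$. The natural map identifies $\N_\Delta$ with this cohomology.
\end{enumerate}
In particular, the maps $\M(\kappa)\to\N_\Delta\to\N$ are injective.
\end{lemma}

\begin{proof}
For (i), we calculate the image of $f\wedge(1-f)$ in $\Lambda^2V_\Gamma$. If $v(f)>0$ or $v(1-f)>0$, one of the factors is trivial. If $v(f)<0$, the two factors have the same class. Otherwise, we obtain $a\wedge(1-a)$ for the residue $a$ of $f$, and every $a\neq0,1$ occurs.

For (ii), all terms commute with filtered unions. We may therefore replace $\Gamma$ by a finitely generated subgroup $\Gamma'$, the subgroup $\Delta$ by $\Delta'=\Delta\cap\Gamma'$, and $V_\Gamma$ by the preimage of $\Gamma'$. The groups $\Delta'$ and $\Gamma''=\Gamma'/\Delta'$ are free. After choosing splittings, the complex becomes
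\[
\big(\M(\kappa)\otimes\Lambda^\star\Delta'\big)\otimes\big(\Lambda^\star\Gamma''\otimes\Sym^\star\Gamma''\big)\,.
\]
The first factor has zero differential. The second is the Koszul complex of a polynomial ring, which is homotopy equivalent to $\Z$ as a complex of abelian groups.
\end{proof}

\begin{lemma}\label{lem:limit}
\begin{enumerate}[(i)]
\item Evaluation at the generic point identifies the stalk $\cK_v$ with the subring of $\M(K)$ generated by the symbols $\{u\}$ with $u\in\cO_v^\times$.
\item For all $q$ and $n$, we have $\varinjlim_{X'}H^q(X',\cK_n)=H^q(\fX,\cK_n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi$ be a sum of symbols of units on an open set $U\subset\fX$. If $\xi$ vanishes in $\M(K)$, then $\xi$ vanishes in $\M(\kappa(v))$ for every $v\in U$, by the injectivity in Lemma \ref{lem:koszul}. We obtain (i).

For (ii), by fact (c) of Section \ref{sec:conventions}, we must show that the sheaf $\cK$ of $\fX$ is the direct limit of the inverse images of the sheaves $\cK$ of the models. Surjectivity on stalks is clear.

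For injectivity, let $\xi$ be a sum of symbols of units on an open set $U'$ of a model $X'$, and suppose that $\xi$ vanishes on the preimage $U\subset\fX$. For a model $X''$ over $X'$, let $T(X'')$ be the set of points $x$ over $U'$ with $\xi(x)\neq0$ in $\M(\kappa(x))$.

If $\xi(x)=0$, the vanishing follows from finitely many relations among finitely many elements of $\kappa(x)^\times$. These elements are units on a nonempty open subset of the reduced closure of $x$, and $\xi$ vanishes at every point of that subset. Hence, $T(X'')$ is closed in the constructible topology, which is compact and Hausdorff.

The sets $T(X'')$ form an inverse system. If all were nonempty, the limit would contain a point $v\in U$. Since $\kappa(v)$ is the direct limit of the residue fields of the images of $v$, we would have $\xi(v)\neq0$, a contradiction. So $\xi$ vanishes on some model.
\end{proof}

Symbols of units are cycles, so Lemma \ref{lem:limit}(i) gives a map of sheaves of differential graded algebras $\cK\to\cC$. To identify the cycles in $\cC^0$, we use a manipulation of symbols familiar from the case of discrete valuation rings \cite{DS}. In the next two statements, we follow the notation of Section \ref{sec:support}.

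\begin{lemma}\label{lem:symbols}
Suppose that $v$ has rank $r\geq1$, and let $w=w_{r-1}$. The ideal of $\cK_w$ generated by the symbols $\{u\}$ with $u\in1+\fm$ is contained in $\cK_v$.
\end{lemma}

\begin{proof}
Let $0\neq m\in\fm$ and $f\in\cO_w^\times$. We show that $\{1-m,f\}$ is a sum of symbols $\{u,a\}$ with $u\in1+\fm$ and $a\in\cO_v^\times$. The lemma then follows by induction on the length of a symbol.

The claim is additive in $f$ and holds for $f\in\cO_v^\times$. The group $\cO_w^\times/\cO_v^\times=\Delta_{r-1}$ is archimedean and convex in $\Gamma$, so it is generated by its elements $\gamma$ with $0<\gamma\leq v(m)$. We may therefore assume that $0<v(f)\leq v(m)$.

If $v(f)=v(m)$, then $\{1-m,f\}=\{1-m,f/m\}$. If $v(f)<v(m)$, define $g$ by $1-g=(1-m)(1-f)$. Then $v(g)=v(f)$, and
\[
\{1-m,f\}=\{1-g,f\}=\{1-g,f/g\}\,.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:exact}
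For every $n$, the sequence
\[
0\to\cK_n\to\cC_n^0\to\cC^1_n\to\cdots\to\cC^n_n\to0
\]
of sheaves on $\fX$ is exact.
\end{proposition}

\begin{proof}
We prove exactness at $v$ by induction on the rank $r$, for all $n$ at once. Cohomology is indexed by $q$. If $r=0$, then $\cC_v=\M(K)=\cK_v$.

Let $r\geq1$, and write $w=w_{r-1}$, $\Delta=\Delta_{r-1}$, and $J=J_{r-1}$. By Lemma \ref{lem:koszul}(i), $\N=\M(K)/I_r$. Since $I_i\subset I_r$ for all $i$, formula \eqref{eq:stalk} gives a commutative diagram of complexes
\[
\begin{array}{ccccccccc}
0&\to&\N\otimes J&\to&\cC_v&\to&\cC_w&\to&0\\[2pt]
&&\|&&\downarrow&&\downarrow&&\\[2pt]
0&\to&\N\otimes J&\to&\N\otimes S&\to&\N\otimes S/J&\to&0\,.
\end{array}
\]
The lower row is exact since $S/J$ is torsion-free. In the upper row, $\cC_w$ is the quotient of $\cC_v$ by the image of $\M(K)\otimes J$, by \eqref{eq:stalk} for $v$ and $w$. The first map of the upper row is injective by comparison with the lower row. So both rows are exact.

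We apply Lemma \ref{lem:koszul}(ii) to the lower row. The complex $\N\otimes J$ has cohomology only for $q=1$, and
\[
H^1(\N\otimes J)=\N_\Delta/\M(\kappa)\,.
\]
By induction, $\cC_w$ has cohomology only for $q=0$, equal to $\cK_w$. Therefore, $H^q(\cC_v)=0$ for $q\geq2$, and there is an exact sequence
\[
0\to H^0(\cC_v)\to\cK_w\to\N_\Delta/\M(\kappa)\to H^1(\cC_v)\to0\,.
\]
The middle arrow is induced by the natural map $\cK_w\to\N_\Delta$. The latter is surjective since $\cO_w^\times\to V_\Delta$ is surjective. Hence, $H^1(\cC_v)=0$.

By the definition of $\N_\Delta$, the kernel of $\Lambda^\star(\cO_w^\times/\{\pm1\})\to\N_\Delta$ is generated by $1+\fm$ and by the elements $a\wedge(1-a)$ with $a,1-a\in\cO_v^\times$. The elements $a\wedge(1-a)$ already vanish in $\cK_w$. So the kernel of $\cK_w\to\N_\Delta$ is generated by the symbols of $1+\fm$, and is contained in $\cK_v$ by Lemma \ref{lem:symbols}. Since the image of $\cK_v$ in $\N_\Delta$ is $\M(\kappa)$, we conclude that $H^0(\cC_v)=\cK_v$.
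\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}\label{sec:proofgeneral}

By Lemma \ref{lem:differential} and Proposition \ref{prop:acyclic}, $\C(X)=\cC(\fX)$ is a commutative differential graded algebra. By Propositions \ref{prop:acyclic} and \ref{prop:exact}, the map $\cK\to\cC$ is a multiplicative resolution by quasi-flasque sheaves. For every quasi-compact open $U\subset\fX$, we obtain isomorphisms
\[
H^q(U,\cK_n)\cong H^q\big(\cC^\bullet_n(U)\big)
\]
which are compatible with products and restrictions. The case $U=\fX$, together with Lemma \ref{lem:limit}(ii), gives the isomorphisms of the theorem. The vanishing follows since $\cC_n^q=0$ for $q>n$.

Let $U$ be nonempty, and let $n\geq1$. Since $\cR$ is quasi-flasque, the group $\cC^{n-1}_n(U)$ is a quotient of $K^\times\otimes\cP^{n-1}(U)$. Moreover, $\cC^n_n(U)=\cP^n(U)$, and the differential sends $f\otimes P$ to $(\dv f)\cdot P$. By Proposition \ref{prop:pp},
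\begin{equation}\label{eq:open}
\bigoplus_nH^n(U,\cK_n)\ \cong\ \frac{\PP^\star(X)}{I(U)+(\,\dv f:f\in K^\times\,)}\,.
\end{equation}
For $U=\fX$, the right side is $\R^\star(X)$.

For $n=1$, the resolution is $K^\times/\{\pm1\}\to\cD$. It receives a natural map from the complex \eqref{eq:cartier} of each model. Hence, \eqref{eq:open} matches $\cl(\cO(D))$ with $D$. \qed

\begin{thebibliography}{99}

\bibitem{Abhyankar}
{\sc S.~Abhyankar}, {\em On the valuations centered in a local domain}, Amer. J. Math., 78 (1956), pp.~321--348.

\bibitem{BT}
{\sc H.~Bass and J.~Tate}, {\em The Milnor ring of a global field}, in Algebraic $K$-theory II, vol.~342 of Lecture Notes in Math., Springer, 1973.

\bibitem{Billera}
{\sc L.~J. Billera}, {\em The algebra of continuous piecewise polynomials}, Adv. Math., 76 (1989), pp.~170--183.

\bibitem{Brion}
{\sc M.~Brion}, {\em Piecewise polynomial functions, convex polytopes and enumerative geometry}, in Parameter spaces, vol.~36 of Banach Center Publ., 1996, pp.~25--44.

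\bibitem{DS}
{\sc R.~K. Dennis and M.~R. Stein}, {\em $K_2$ of discrete valuation rings}, Adv. Math., 18 (1975), pp.~182--238.

\bibitem{FK}
{\sc K.~Fujiwara and F.~Kato}, {\em Foundations of rigid geometry I}, European Mathematical Society, 2018.

\bibitem{Fulton}
{\sc W.~Fulton}, {\em Intersection theory}, Springer, second~ed., 1998.

\bibitem{FS}
{\sc W.~Fulton and B.~Sturmfels}, {\em Intersection theory on toric varieties}, Topology, 36 (1997), pp.~335--353.

\bibitem{Gillet}
{\sc H.~Gillet}, {\em Riemann--Roch theorems for higher algebraic $K$-theory}, Adv. Math., 40 (1981), pp.~203--289.

\bibitem{HPS}
{\sc D.~Holmes, A.~Pixton, and J.~Schmitt}, {\em Multiplicativity of the double ramification cycle}, Doc. Math., 24 (2019), pp.~545--562.

\bibitem{Kempf}
{\sc G.~R. Kempf}, {\em Some elementary proofs of basic theorems in the cohomology of quasi-coherent sheaves}, Rocky Mountain J. Math., 10 (1980).

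\bibitem{Kerz1}
{\sc M.~Kerz}, {\em The Gersten conjecture for Milnor $K$-theory}, Invent. Math., 175 (2009), pp.~1--33.

\bibitem{Kerz2}
{\sc M.~Kerz}, {\em Milnor $K$-theory of local rings with finite residue fields}, J. Algebraic Geom., 19 (2010), pp.~173--191.

\bibitem{KS}
{\sc M.~Kerz and F.~Strunk}, {\em On the vanishing of negative homotopy $K$-theory}, J. Pure Appl. Algebra, 221 (2017), pp.~1641--1644.

\bibitem{Mikami}
{\sc R.~Mikami}, {\em On tropical cohomology of smooth algebraic varieties}, arXiv:2009.04690.

\bibitem{MPS}
{\sc S.~Molcho, R.~Pandharipande, and J.~Schmitt}, {\em The Hodge bundle, the universal 0-section, and the log Chow ring of the moduli space of curves}, Compos. Math., 159 (2023), pp.~306--354.

\bibitem{PRSS}
{\sc R.~Pandharipande, D.~Ranganathan, J.~Schmitt, and P.~Spelier}, {\em Logarithmic tautological rings of the moduli spaces of curves}, arXiv preprint, 2024.

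\bibitem{Rost}
{\sc M.~Rost}, {\em Chow groups with coefficients}, Doc. Math., 1 (1996), pp.~319--393.

\bibitem{Vishik}
{\sc A.~Vishik}, {\em Isotropic motives}, J. Inst. Math. Jussieu, 21 (2022), arXiv:1904.09263.

\end{thebibliography}

\end{document}
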